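# Standard filtrations and wall-crossing modulo $\ell$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a reductive group over a non-Archimedean local field of residual characteristic $p$, and let $\ell\ne p$ be a prime. Representations of $G$ modulo $\ell$ have no real exponents. We replace these by a *slope*, which can be obtained from the centre of the centralizer of a Langlands parameter. For every slope, we prove that the injective hull of an irreducible representation is filtered by modules induced from tempered representations, with BGG reciprocity, and that extensions between tempered representations can be computed in the tempered category. We then prove that the tempered categories attached to generic slopes are all derived equivalent. The equivalences represent the fundamental groupoid of a hyperplane complement, and the Aubert–Zelevinsky involution corresponds to reversing the slope. There is no condition on $G$ or on $\ell$, and torsion coefficients are allowed.

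*Mathematics Subject Classification:* 22E50, 18G80.

*Keywords and phrases:* modular representations, $p$-adic reductive groups, tempered representations, Zelevinsky involution, derived equivalences.

## Introduction

**1.** Let $G$ be a connected reductive group over a non-Archimedean local field $F$ of residual characteristic $p$. The Langlands classification [BW, Si] describes the irreducible complex representations of $G$ in terms of tempered representations of Levi subgroups. Meyer [Me] proved its homological complement: extensions between tempered representations are the same over the Hecke algebra and over the Schwartz algebra. Opdam and Solleveld [OS] used this comparison to compute these extensions.

**2.** For $\mathrm{GL}_n(F)$, Zelevinsky [Ze] found a second classification, and an involution exchanging it with that of Langlands. Aubert [Au] extended the involution to all groups. In characteristic $\ell\neq p$ it no longer preserves irreducibility. Vignéras [Vi2], and Mínguez and Sécherre [MS4] for inner forms of $\mathrm{GL}_n$, showed that the image of an irreducible representation $\pi$ still contains a single term $\pi^\star$ with the cuspidal support of $\pi$.

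**3.** The analytic half of the complex theory has no evident analogue over $\overline{\mathbf F}_\ell$, whose multiplicative group is torsion. Dat [Da1] developed a theory of tempered representations over valued fields, and Mínguez and Sécherre [MS2] obtained a Langlands classification for banal representations of $\mathrm{GL}_m(D)$. At non-banal primes there are two further difficulties. Induced representations may have cuspidal constituents, and the category has infinite cohomological dimension.

**4.** A different mechanism is known for quiver Hecke algebras. There one chooses a convex order on the roots, and obtains standard modules [KR, TW] and, in finite and affine types, stratifications of the module category [Ka, BKM, Mc, KM]. See [Mu, RI] for more recent work. In type A, these results concern modules over affine Hecke algebras. They do not see the cuspidal non-supercuspidal representations of $\mathrm{GL}_n(F)$.

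**5.** In this article we take from that theory the idea that exponents can be *chosen*, and apply it to an arbitrary group $G$. A *slope* $\theta$ attaches to each irreducible representation of each Levi subgroup $M$ a vector in $X^*(M)\otimes\mathbf R$, compatibly with extensions, induction and conjugation (Definition 1.3). Slopes form a real vector space. Over $\mathbf C$, the modulus of the central character is a slope. In any characteristic, so is every real cocharacter of the centre of the centralizer of a semisimple Langlands parameter.

Casselman's inequalities define the $\theta$-tempered representations. For a dominant vector $\mu$, let $\mathcal T_\mu$ be the category of locally finite tempered representations of slope $\mu$ of the Levi subgroup defined by $\mu$. Let $\nabla_\mu$ and $\Delta_\mu$ denote induction along the standard parabolic subgroup and along its opposite. Langlands' argument carries over without difficulty: each irreducible representation is the socle of a unique $\nabla_\mu\sigma$ (Proposition 2.2). Our first main result concerns the whole category (Theorem 2.4).

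**Theorem 1.** *Let $\theta$ be a slope.*

1. *The injective hull of an irreducible representation $\pi$ has a finite filtration with quotients $\nabla_\mu(E_\sigma)$, where $\sigma\in\mathcal T_\mu$ is irreducible and $E_\sigma$ is its injective hull in $\mathcal T_\mu$. The quotient $\nabla_\mu(E_\sigma)$ occurs $[\Delta_\mu\sigma:\pi]$ times.*
2. *Extension groups between locally finite tempered representations are the same, in all degrees, in the tempered category and in the category of all smooth representations.*

**6.** We then let the slope vary. Fix a block $b$ of the category of representations of finite length, and a finite-dimensional space $\Theta$ of slopes. The tempered part of $b$ changes only when $\theta$ crosses one of finitely many hyperplanes of $\Theta$, called walls. Our second main result is the following (Theorem 4.2).

**Theorem 2.** *The bounded derived categories of $\theta$-tempered representations of finite length in $b$, for $\theta\in\Theta$ outside the walls, are canonically equivalent. Up to isomorphism of functors, these equivalences define a representation of the fundamental groupoid of the complement of the complexified walls.*

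In particular, the number of tempered irreducible representations in $b$ is the same in all chambers. The equivalences are not exact, already for $\mathrm{GL}_2$ (Example 4.6).

**7.** The Aubert involution fits into this picture as the passage from $\theta$ to $-\theta$ (Theorem 4.4). It exchanges the two stratifications. When Casselman's inequalities are strict, it is inverse, up to sign and on Grothendieck groups, to the equivalence which crosses all the walls.

**8.** Here is the strategy. In Section 2 we reduce Theorem 1 to one statement: the intertwining operator $\Delta_\mu\tau\to\nabla_\mu\tau$ is surjective when $\tau$ is injective in $\mathcal T_\mu$. Section 3 proves this by a divisibility argument. A formal unramified twist does not change slopes, and it makes the operator invertible at the cost of a pole of finite order. An injective object absorbs that pole. The argument needs neither finite cohomological dimension nor any knowledge of cuspidal representations. Its deep input is the finiteness theorem of Dat, Helm, Kurinczuk and Moss [DHKM].

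**9.** Theorem 2 is proved in Section 4. The tempered categories on the two sides of a wall turn out to be the two orthogonals of one subcategory, inside the tempered category of the wall. This use of mutation is borrowed from variation of geometric invariant theory [HLSh, HLSa].

**10.** We end with two remarks. First, our results say nothing about a block in which every representation is tempered for every slope. Nor do we classify the tempered irreducible representations in general. For $\mathrm{GL}_m(D)$ we count them, and find that most supercuspidal supports carry none (Proposition 4.5).

Second, slopes can be chosen compatibly with reduction modulo $\ell$, which the usual real exponents cannot. This makes decomposition matrices block triangular, with tempered diagonal blocks (Proposition 4.7).

## Notation and conventions

**1.** We fix a prime $\ell\ne p$ and an algebraically closed field $R$ which is a $\mathbf Z_\ell$-algebra, for instance $\overline{\mathbf F}_\ell$ or $\overline{\mathbf Q}_\ell\simeq\mathbf C$. We fix a noetherian local $\mathbf Z_\ell$-algebra $\Lambda$ with residue field $R$, and a square root in $\Lambda$ of the residual cardinality $q$ of $F$. The reader may take $\Lambda=R$.

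**2.** Representations are smooth, with coefficients in $\Lambda$. The irreducible ones are $R$-representations. They are admissible, with endomorphism ring $R$. A *constituent* is an irreducible subquotient. A representation is *locally finite* if it is the union of its subrepresentations of finite length. Unless stated otherwise, $\mathrm{Ext}$ is computed among all smooth representations.

**3.** A *block* is a class of irreducible representations for the equivalence relation generated by $\mathrm{Ext}^1\neq0$. A locally finite representation is the direct sum of its components in the various blocks. An extension of two non-isomorphic irreducible representations is killed by the maximal ideal of $\Lambda$, so blocks depend only on $R$.

**4.** We fix a minimal parabolic subgroup $P_0=M_0N_0$, with maximal split torus $A_0$, set of simple roots $S$ and Weyl group $W$. All Levi and parabolic subgroups contain $M_0$. The standard parabolic subgroup attached to $I\subseteq S$ is $P_I=M_IN_I$. The opposite of $P$ is $\bar P$, and the split centre of $M$ is $A_M$.

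**5.** We give $\mathfrak a=X^*(A_0)\otimes\mathbf R$ a $W$-invariant scalar product, and identify it with its dual. The orthogonal projection of $\lambda$ to $\mathfrak a_M=X^*(M)\otimes\mathbf R$ is written $\lambda_M$. Let $C$ be the cone of dominant vectors. For $\mu\in C$, let $I_\mu$ be the set of simple roots orthogonal to $\mu$, and let $P_\mu=M_\mu N_\mu$ be the corresponding parabolic subgroup. The stabilizer of $\mu$ is $W_{I_\mu}$, and $\langle w\mu,u\rangle\le\langle\mu,u\rangle$ for all $u\in C$ and $w\in W$.

**6.** Let $P=MN$ be a maximal proper parabolic subgroup of a Levi subgroup $M'$. We write $\varpi_P$ for the unit vector of $\mathfrak a_M\cap\mathfrak a_{M'}^\perp$ which is positive on the roots of $N$. Thus $\varpi_{\bar P}=-\varpi_P$.

**7.** For a cocharacter $y$ of $A_0$, we write $a_y$ for its value at a fixed uniformizer of $F$.

## 1. Preliminaries

### 1.1. Parabolic functors

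Let $i_P$ and $r_P$ denote normalized parabolic induction and restriction. They are exact and preserve finite length and local finiteness, and $r_P$ is left adjoint to $i_P$ [Vi1, II.2, II.5].

We use the geometric lemma [BZ; Da1, §2] in the following form. Let $I,J\subseteq S$, let $Q$ be $P_I$ or $\bar P_I$, and let $\tau$ be a representation of $M_I$. Then $r_{P_J}i_Q\tau$ has a filtration with quotients

$$
i^{M_J}_{M_J\cap wQw^{-1}}\bigl(w\cdot r^{M_I}_{M_I\cap P_{I_w}}\tau\bigr),\qquad I_w=I\cap w^{-1}J. \tag{1.1}
$$

Here $w$ runs over the elements of minimal length in the double cosets $W_JwW_I$. Such an element sends $I$ to positive roots.

### 1.2. Finiteness

Let $\mathfrak Z$ be the centre of the category of representations of $G$.

**Theorem 1.1** ([DHKM, Theorem 1.2, Corollaries 1.3 and 1.5]).

1. *The functor $r_P$ is right adjoint to $i_{\bar P}$.*
2. *Let $V$ be finitely generated. The image of $\mathfrak Z$ in $\mathrm{End}_G(V)$ is a finitely generated $\Lambda$-algebra, and $V^H$ is a finitely generated $\mathfrak Z$-module for every compact open subgroup $H$.*
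3. *The functor $i_P$ preserves finite generation, and $r_P$ preserves admissibility.*

We also use the decomposition by depth [Vi1, II.5; Da2, Appendix]. It implies that, given a finitely generated representation or a block, there is an open pro-$p$ subgroup $H$ which fixes a non-zero vector in each of its constituents or members.

**Lemma 1.2.** *Every block is finite. The injective hull of a locally finite representation is locally finite.*

*Proof.* The members of a block have the same annihilator $\mathfrak m$ in $\mathfrak Z$. For $H$ as above, their $H$-invariants are distinct simple modules over the Hecke algebra of $H$ modulo $\mathfrak m$. This algebra is finite-dimensional over $R$ by Theorem 1.1(2).

Let $X$ be locally finite, let $V$ be a finitely generated subrepresentation of its injective hull, and choose $H$ as above for $V$. The module $V^H$ is noetherian over $\mathfrak Z$. Its submodule $(V\cap X)^H$ is therefore killed by a finite product $\mathfrak n$ of annihilators of irreducible representations. By the Artin–Rees lemma, $\mathfrak n^nV^H\cap X=0$ for large $n$. Hence $\mathfrak n^nV\cap X=0$, and so $\mathfrak n^nV=0$. Then $V^H$ has finite length over $\Lambda$, and $V$ has finite length. ∎

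Consequently, all $\mathrm{Ext}$ groups vanish between locally finite representations which have no block in common.

### 1.3. Slopes

**Definition 1.3.** A *slope* $\theta$ attaches a vector $\theta(\sigma)\in\mathfrak a_M$ to each irreducible representation $\sigma$ of each Levi subgroup $M$, subject to three conditions.

- **(S1)** The function $\theta$ is constant on each block of $M$.
- **(S2)** If $\sigma$ is a constituent of $i_Q^M\tau$ with $\tau$ irreducible, then $\theta(\sigma)=\theta(\tau)_M$.
- **(S3)** One has $\theta(w\cdot\sigma)=w\,\theta(\sigma)$ for $w\in W$.

By (S1), a locally finite representation is a direct sum of representations each of whose constituents have a single slope. An *exponent* of $X$ along $P$ is the slope of a constituent of $r_PX$.

**Lemma 1.4.** *If $\sigma$ is an irreducible representation of $M$ and $\lambda$ is an exponent of $\sigma$, then $\lambda_M=\theta(\sigma)$.*

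*Proof.* The summand of slope $\lambda$ of the Jacquet module has an irreducible quotient $\tau$. Then $\sigma$ embeds in a representation induced from $\tau$, and (S2) applies. ∎

**Definition 1.5.** A locally finite representation of a Levi subgroup is *tempered*, or *$\theta$-tempered*, if $\langle\lambda,\varpi_P\rangle\le0$ for every maximal proper parabolic subgroup $P$ and every exponent $\lambda$ along $P$.

By (S3), it suffices to consider standard $P$. Temperedness passes to subquotients and extensions.

Let $\tau$ be a tempered representation of $M_I$ of slope $\mu$, and let $\lambda$ be an exponent along $M_I\cap P_J$, where $J\subseteq I$. Then

$$
\lambda-\mu\ \in\ \sum_{\alpha\in J}\mathbf R\,\alpha\;-\sum_{\alpha\in I\smallsetminus J}\mathbf R_{\ge0}\,\alpha. \tag{1.2}
$$

Indeed, $\lambda-\mu$ lies in the span of $I$ by Lemma 1.4. Its coefficient on $\alpha\in I\smallsetminus J$ is a positive multiple of $\langle\lambda,\varpi_P\rangle$, where $P=M_I\cap P_{I\smallsetminus\{\alpha\}}$. By Lemma 1.4 again, the projection of $\lambda$ to $\mathfrak a_{M_{I\smallsetminus\{\alpha\}}}$ is an exponent along $P$.

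### 1.4. Examples

**(a) Absolute values.** Suppose that $R$ has an absolute value, and let $\omega_\sigma$ be the central character of $\sigma$. The formula
$$\langle\theta(\sigma),y\rangle=\log|\omega_\sigma(a_y)|,\qquad y\in X_*(A_M),$$
defines a slope. Over $\mathbf C$, Definition 1.5 is then Casselman's criterion for essential temperedness. For other valued fields it is the definition of [Da1].

**(b) Langlands parameters.** Fargues and Scholze attach to $\sigma$ a semisimple parameter $\varphi_\sigma$ with values in ${}^LM(R)$ [FS, Theorem I.9.6]. It is read off from the action of the centre, so it is constant on blocks. It is compatible with isomorphisms of groups and with parabolic induction.

Fix a semisimple parameter $\varphi$ of $G$, and a cocharacter $\xi$ of the centre of its centralizer in $\hat G$. Suppose that $\varphi_\sigma$, viewed in ${}^LG$, equals $g\varphi g^{-1}$. The cocharacter $g\xi g^{-1}$ does not depend on the choice of $g$. It commutes with the torus $(Z(\hat M)^{W_F})^\circ$, whose centralizer is $\hat M$, so it is a cocharacter of $\hat M$. It also commutes with $\varphi_\sigma$. Its image in $X_*(\hat M_{\rm ab})\otimes\mathbf R$ is therefore $W_F$-invariant, and defines a vector $\theta(\sigma)\in\mathfrak a_M$. For all other $\sigma$, put $\theta(\sigma)=0$.

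This is a slope: the projection in (S2) is the map induced by $\hat L_{\rm ab}\to\hat M_{\rm ab}$, for $L\subseteq M$. The construction is additive in $\xi$, so it extends to real cocharacters.

**(c) Inner forms of $\mathrm{GL}_n$.** Let $R=\overline{\mathbf F}_\ell$, and let $\rho$ be a supercuspidal representation of some $\mathrm{GL}_k(D)$. Let $\nu_\rho$ and $q_\rho$ be the character and the parameter attached to $\rho$ in [MS4, §1.2]. Assume that $q_\rho$ has order $e\ge2$ in $R^\times$. The twists $\rho\nu_\rho^i$, for $i\in\mathbf Z/e$, are then distinct [MS3, Lemme 4.45].

Choose real numbers $t_i$. Put $t(\rho\nu_\rho^i)=t_i$, and put $t=0$ on all other supercuspidal representations. For an irreducible representation $\pi$ of $\mathrm{GL}_m(D)$ with supercuspidal support $\omega_1+\dots+\omega_n$, put
$$s(\pi)=\frac1m\sum_j\deg(\omega_j)\,t(\omega_j),\qquad\theta(\pi)=(s(\pi),\dots,s(\pi))\in\mathbf R^m.$$
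Define $\theta$ on Levi subgroups factor by factor.

Condition (S3) is clear, and (S2) follows from the uniqueness of supercuspidal support [MS1]. Condition (S1) follows from [DS]: the supercuspidal supports of two members of a block lie termwise in the same blocks, and each $\rho\nu_\rho^i$ is alone in its block because $q_\rho\neq1$.

## 2. Standard modules

In this section we fix a slope $\theta$.

### 2.1. The basic inequality

For $\mu\in C$, let $\mathcal T_\mu$ be the category of locally finite tempered representations of $M_\mu$ of slope $\mu$. On $\mathcal T_\mu$, put
$$\nabla_\mu=i_{P_\mu},\qquad\Delta_\mu=i_{\bar P_\mu}.$$
For a locally finite representation $X$ of $G$, let $r^\mu X$ be the summand of slope $\mu$ in $r_{P_\mu}X$. These functors are exact. The two adjunctions and Lemma 1.2 give

$$
\mathrm{Ext}^*(X,\nabla_\mu\tau)=\mathrm{Ext}^*(r^\mu X,\tau),\qquad
\mathrm{Ext}^*(\Delta_\mu\tau,X)=\mathrm{Ext}^*(\tau,r^\mu X). \tag{2.1}
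$$

**Lemma 2.1.** *Let $\tau$ be a tempered representation of $M_I$ whose slope $\mu$ is dominant. Let $X$ be $i_{P_I}\tau$ or $i_{\bar P_I}\tau$.*

1. *If $\lambda$ is an exponent of $X$ along $P_J$ and $u\in C\cap\mathfrak a_{M_J}$, then $\langle\lambda,u\rangle\le\langle\mu,u\rangle$.*
2. *Suppose that $I=I_\mu$. Then $r^{\mu'}X=0$ whenever $\mu'\ne\mu$ and $|\mu'|\ge|\mu|$. The adjunction maps $r^\mu\nabla_\mu\tau\to\tau$ and $\tau\to r^\mu\Delta_\mu\tau$ are isomorphisms.*

*Proof.* We may assume that $\tau$ has finite length. By (1.1), (S2) and (S3), we have $\lambda=(w\lambda')_{M_J}$, where $\lambda'$ is an exponent of $\tau$ along $M_I\cap P_{I_w}$. The roots in $wI_w$ belong to $J$, so they are orthogonal to $u$. The other roots in $wI$ are positive. Hence (1.2) gives
$$\langle\lambda,u\rangle=\langle w\lambda',u\rangle\le\langle w\mu,u\rangle\le\langle\mu,u\rangle.$$

If $r^{\mu'}X\neq0$, take $\lambda=u=\mu'$. We get $|\mu'|^2\le\langle\mu,\mu'\rangle$, so $|\mu'|<|\mu|$ unless $\mu'=\mu$.

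If the term of (1.1) indexed by $w$ contributes to $r^\mu X$, the same inequalities give $|\mu|^2\le\langle w\mu,\mu\rangle$. Then $w\mu=\mu$, so $w\in W_I$ and $w=1$. Thus $r^\mu X\simeq\tau$. Since induction is exact and faithful, the first adjunction map is surjective and the second is injective. Comparing lengths shows that both are bijective. ∎

### 2.2. The irreducible representations

The next proof is that of Langlands, arranged as a maximization in the manner of Kempf [Ke].

**Proposition 2.2.** *Let $\sigma\in\mathcal T_\mu$ be irreducible.*

1. *The representation $\nabla_\mu\sigma$ has a unique irreducible subrepresentation $L(\mu,\sigma)$. It is the unique irreducible quotient of $\Delta_\mu\sigma$, and $r^\mu L(\mu,\sigma)=\sigma$.*
2. *Every irreducible representation of $G$ is $L(\mu,\sigma)$ for a unique pair $(\mu,\sigma)$.*
3. *The representation $L(\mu,\sigma)$ occurs once in $\nabla_\mu\sigma$ and once in $\Delta_\mu\sigma$. Their other constituents $L(\mu',\sigma')$ satisfy $|\mu'|<|\mu|$.*

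*Proof.* By Lemma 2.1, exactly one constituent of $\nabla_\mu\sigma$, counted with multiplicity, survives $r^\mu$. The same holds for $\Delta_\mu\sigma$. By (2.1), every irreducible subrepresentation of the first and every irreducible quotient of the second survives. Also by (2.1), there is a non-zero map $\Delta_\mu\sigma\to L(\mu,\sigma)$. This proves (1).

By Lemma 2.1, $\mu$ is the unique vector of largest norm such that $r^\mu L(\mu,\sigma)\ne0$. This gives the uniqueness in (2).

Let $\pi$ be irreducible. Consider the triples $(J,\lambda,u)$, where $\lambda$ is an exponent of $\pi$ along $P_J$ and $u\in C\cap\mathfrak a_{M_J}$. The function
$$f=2\langle\lambda,u\rangle-|u|^2$$
attains its maximum, at $(J,\lambda,\mu)$ say. Put $I=I_\mu$, which contains $J$. By Lemma 1.4 we may replace $(J,\lambda)$ by $(I,\lambda_{M_I})$. Then $f=|\lambda|^2-|\lambda-u|^2$, and $\mu$ is interior to $C\cap\mathfrak a_{M_I}$. Hence $\lambda=\mu$. So $r^\mu\pi\neq0$, and the maximum is $|\mu|^2$.

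Suppose that $r^\mu\pi$ is not tempered. It then has an exponent $\lambda'$ along a maximal standard parabolic subgroup $P$ of $M_I$ with $\langle\lambda',\varpi_P\rangle>0$. For small $\varepsilon>0$, the vector $u=\mu+\varepsilon\varpi_P$ is dominant and gives
$$f=|\mu|^2+2\varepsilon\langle\lambda',\varpi_P\rangle-\varepsilon^2>|\mu|^2.$$
This is impossible. So an irreducible quotient $\sigma$ of $r^\mu\pi$ lies in $\mathcal T_\mu$, and $\pi$ embeds in $\nabla_\mu\sigma$. This proves (2). Finally, (3) follows from Lemma 2.1(2), because $r^{\mu'}L(\mu',\sigma')\ne0$. ∎

We call $\mu$ the *parameter* of $L(\mu,\sigma)$. Let $\mathcal C_{\le c}$ be the category of locally finite representations whose constituents have parameters of norm $\le c$, and define $\mathcal C_{<c}$ similarly.

In a given block, the projection $z=\mu_G$ of the parameter is constant. The tempered members are those with $\mu=z$. So the tempered part of the block is its intersection with $\mathcal C_{\le|z|}$.

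**Corollary 2.3.** *Let $c\geq 0$.*

1. *The functor $r^\mu$ vanishes on $\mathcal C_{<|\mu|}$. If $|\mu|=c$, it sends $\mathcal C_{\le c}$ to $\mathcal T_\mu$ and kills the irreducible objects of $\mathcal C_{\le c}$ whose parameter is not $\mu$.*
2. *Let $x$ be an element of the Grothendieck group such that $r^\mu x=0$ whenever $|\mu|>c$. Then all the terms of $x$ lie in $\mathcal C_{\le c}$, and for $|\mu|=c$ we have $r^\mu x=\sum_\sigma[x:L(\mu,\sigma)]\,\sigma$.*

*Proof.* The first assertion follows from Lemma 2.1 and Proposition 2.2. For the second, apply it to the terms of $x$ whose parameter has the largest norm. ∎

### 2.3. The main theorem and a first reduction

For a locally finite representation $E$, let $E_{\le c}$ and $E_{<c}$ be its largest subrepresentations in $\mathcal C_{\le c}$ and $\mathcal C_{<c}$.

**Theorem 2.4.** *Let $c\ge0$.*

1. *Let $E$ be a locally finite injective representation lying in one block. For $|\mu|=c$, the object $E^\mu=r^\mu E_{\le c}$ is injective in $\mathcal T_\mu$, and there is an exact sequence*
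$$0\to E_{<c}\to E_{\le c}\to\bigoplus_{|\mu|=c}\nabla_\mu E^\mu\to0.$$
2. *If $E$ is the injective hull of an irreducible representation $\pi$, then $E^\mu=\bigoplus_\sigma E_\sigma^{\,[\Delta_\mu\sigma:\pi]}$, where $E_\sigma$ is the injective hull of $\sigma$ in $\mathcal T_\mu$.*
3. *For $X,Y\in\mathcal C_{\le c}$, the map $\mathrm{Ext}^*_{\mathcal C_{\le c}}(X,Y)\to\mathrm{Ext}^*(X,Y)$ is bijective.*

Since blocks are finite, only finitely many $E^\mu$ are non-zero. Theorem 1 follows, its second part by taking $c=|z|$ in each block.

For $\tau\in\mathcal T_\mu$, the isomorphism $\tau\simeq r^\mu\nabla_\mu\tau$ corresponds by (2.1) to a morphism
$$j_\tau:\Delta_\mu\tau\to\nabla_\mu\tau.$$
It is natural in $\tau$, and non-zero when $\tau\ne0$.

**Proposition 2.5.** *Suppose that $j_\tau$ is surjective for every $\mu$ and every injective object $\tau$ of $\mathcal T_\mu$. Then Theorem 2.4 holds.*

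*Proof.* Let $|\mu|=c$ and $\tau\in\mathcal T_\mu$. Since $\Delta_\mu\tau\in\mathcal C_{\le c}$, we have
$$\mathrm{Hom}(\tau,E^\mu)=\mathrm{Hom}(\Delta_\mu\tau,E_{\le c})=\mathrm{Hom}(\Delta_\mu\tau,E).$$
This is exact in $\tau$, so $E^\mu$ is injective. Taking $\tau$ irreducible computes the socle of $E^\mu$, which gives (2).

Let $f:E_{\le c}\to\bigoplus\nabla_\mu E^\mu$ be the map given by adjunction. By Lemma 2.1, $r^\mu f$ is an isomorphism for every $\mu$ of norm $c$. So the kernel and cokernel of $f$ lie in $\mathcal C_{<c}$. By (2.1), $f$ vanishes on $E_{<c}$, which is therefore its kernel.

Also by (2.1), there is no non-zero map from $\Delta_\mu E^\mu$ to the cokernel. By hypothesis $\nabla_\mu E^\mu$ is a quotient of $\Delta_\mu E^\mu$, so the cokernel is zero. This proves (1).

For (3), we may work in one block. It suffices to show that $\mathrm{Ext}^n(X,Y)=0$ for $n>0$ when $Y$ is injective in $\mathcal C_{\le c}$. Let $E$ be the injective hull of $Y$ among all representations. It is locally finite by Lemma 1.2, and $E_{\le c}=Y$. By (1), the quotient $E/Y$ has a finite filtration by modules $\nabla_\mu\tau$ with $|\mu|>c$. For such $\mu$ we have $r^\mu X=0$, so $\mathrm{Ext}^*(X,E/Y)=0$ by (2.1). The long exact sequence gives the result. ∎

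### 2.4. Partial conclusion

It remains to prove that $j_\tau$ is surjective on injective objects. This is far from true on irreducible objects, where the image of $j_\sigma$ is only $L(\mu,\sigma)$.

## 3. The intertwining operator

### 3.1. An irreducibility statement

The following form of generic irreducibility is due to Dat [Da1] when $G$ has a discrete cocompact subgroup. We follow his use of valuations, with Theorem 1.1 in place of that hypothesis.

Let $k$ be an algebraically closed field containing $R$, with a non-Archimedean absolute value which is trivial on $R$. In this paragraph, slopes and temperedness refer to Example 1.4(a) over $k$. For a Levi subgroup $L$, let $\mathfrak Z_L$ be the centre of the category of its $R$-representations.

**Lemma 3.1.** *Let $\tau$ be an irreducible tempered $k$-representation of slope $0$ of a standard Levi subgroup $L$. Then $\mathfrak Z_L$ acts on $\tau$ by scalars of absolute value $\le1$.*

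*Proof.* Let $Y$ be the finitely generated monoid of cocharacters of $A_0$ which are dominant for $L$. Let $H\subseteq L$ be an open pro-$p$ subgroup with an Iwahori decomposition with respect to the standard parabolic subgroups, and let $e_H$ be its idempotent.

The operators $T_y=e_Ha_ye_H$ on $\tau^H$ satisfy $T_yT_{y'}=T_{y+y'}$ for $y,y'\in Y$. By Jacquet's lemma [Vi1, II.3], $T_y$ is nilpotent on the kernel of the map from $\tau^H$ to the Jacquet module defined by $y$. A non-zero eigenvalue of $T_y$ therefore has absolute value $\exp\langle\lambda,y\rangle$ for some exponent $\lambda$. This is at most $1$ by (1.2). Hence the $T_y$ form a bounded set.

By the Cartan decomposition, $L=\Omega\,\{a_y: y\in Y\}\,\Omega$ for a compact set $\Omega$. As $H$ can be taken arbitrarily small, all matrix coefficients of $\tau$ are bounded. The absolute value is ultrametric and trivial on $R$, so the whole Hecke $R$-algebra of $H$ acts on $\tau^H$ through a bounded set. In particular, the powers of any element of $\mathfrak Z_L$ are bounded on $\tau^H$. ∎

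**Lemma 3.2.** *Let $\tau$ be as in Lemma 3.1. Suppose that $\tau$ is a constituent of $i_Q^L(\rho_k\psi)$, where $\rho$ is an irreducible $R$-representation of the Levi factor $L'$ of $Q$, and $\psi$ is an unramified $k$-character of $L'$. Then $\psi$ has slope $0$.*

*Proof.* Let $\Gamma$ be the quotient of $L'$ by the subgroup generated by its compact subgroups. The representation $U=i_Q^L(\rho\otimes R[\Gamma])$ is finitely generated by Theorem 1.1(3). Choose $H$ such that $U^H$ generates $U$.

The $\mathfrak Z_L$-module $U^H$ is finitely generated. So each $\gamma\in\Gamma$, acting as an endomorphism of $U$, satisfies a monic equation with coefficients in $\mathfrak Z_L$. Specialize at $\psi$ and pass to $\tau$. By Lemma 3.1 we obtain $|\psi(\gamma)|\le1$. As $\Gamma$ is a group, $|\psi|=1$. ∎

**Proposition 3.3.** *Let $\eta\in C$. Let $\sigma$ be an irreducible $R$-representation of $M_\eta$, and let $\chi$ be an unramified $k$-character of $M_\eta$ of slope $\eta$. Then $i_{P_\eta}(\sigma_k\chi)$ is irreducible.*

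*Proof.* All the exponents of $\sigma_k$ vanish, so $\sigma_k\chi$ is tempered of slope $\eta$. We apply Proposition 2.2 over $k$.

Let $L(\mu,\tau)$ be a constituent of the induced representation, and put $L=M_\mu$. By (1.1), $\tau$ is a constituent of $i_Q^L(\rho_k\cdot w\chi)$ for some $w$, some $Q$ and some irreducible $R$-representation $\rho$.

Since $k^\times$ is divisible, there is an unramified character $\chi'$ of $L$ which agrees with $\omega_\tau$ on the $a_y$, for $y\in X_*(A_L)$. Then $\tau\chi'^{-1}$ is tempered of slope $0$. Lemma 3.2 gives $w\eta=\mu$, hence $\mu=\eta$. By Proposition 2.2(3), there is only one constituent with this parameter. ∎

### 3.2. Divisibility

We return to an arbitrary slope, and fix $\mu\in C$. Put $M=M_\mu$ and $\nabla=\nabla_\mu$. Choose a dominant rational character $\eta$ of $M$ with $M_\eta=M$, and put
$$\chi(m)=(1+t)^{\mathrm{val}_F\,\eta(m)}\in\Lambda[[t]]^\times,\qquad m\in M.$$
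For $\tau\in\mathcal T_\mu$ of finite length and $n\ge1$, put
$$\tau_n=\bigl(\tau\otimes_\Lambda\Lambda[t]/(t^n)\bigr)\chi.$$
Since $\chi\equiv1$ modulo $t$, this is an iterated extension of copies of $\tau$. It therefore belongs to $\mathcal T_\mu$. Multiplication by $t$ is an endomorphism of $\tau_n$, so it commutes with $j_{\tau_n}$.

**Lemma 3.4.** *For every open pro-$p$ subgroup $H$ of $G$, there is an integer $a\ge0$ such that $t^a(\nabla\tau_n)^H$ is contained in the image of $j_{\tau_n}$ for all $n$.*

*Proof.* The $H$-invariants of the cokernel of $j_{\tau_n}$ form a right exact functor of $\tau$. So the assertion is stable under extensions, and we may assume that $\tau$ is irreducible.

Put $V=i_{P_\mu}\bigl((\tau\otimes_RR[[t]])\chi\bigr)$. Its invariants under an open pro-$p$ subgroup are free of finite rank over $R[[t]]$, and $V/t^nV=\nabla\tau_n$.

Let $k$ be an algebraic closure of $R((t))$. Give $R(t)$ the absolute value $\exp(\deg)$, and extend it to $k$. For this absolute value, which is not the $t$-adic one, $\chi$ has slope $\eta$. By Proposition 3.3, $V\otimes k$ is irreducible. Hence so is $V[1/t]$ over $R((t))$.

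Let $V'\subseteq V$ consist of the vectors whose class modulo $t^n$ lies in the image of $j_{\tau_n}$ for every $n$. It is an $R[[t]][G]$-submodule. The images of the $j_{\tau_n}$ form an inverse system with surjective transition maps, and so do their invariants under any open pro-$p$ subgroup. By completeness, $V'$ maps onto each of these images, and the same is true on $H$-invariants.

Since $j_\tau\neq0$, we have $V'\ne0$, and so $V'[1/t]=V[1/t]$. Therefore $t^aV^H\subseteq V'$ for some $a$. Reducing modulo $t^n$ gives the result. ∎

**Proposition 3.5.** *If $T$ is injective in $\mathcal T_\mu$, then $j_T$ is surjective.*

*Proof.* Let $v\in\nabla T$. Then $v\in(\nabla\tau)^H$ for some subrepresentation $\tau\subseteq T$ of finite length and some $H$. Take $a$ as in Lemma 3.4, and put $n=a+1$.

Multiplication by $t^a$ embeds $\tau$ in $\tau_n$. This embedding sends $v$ into $t^a(\nabla\tau_n)^H$, hence into the image of $j_{\tau_n}$. Since $T$ is injective, the inclusion $\tau\subseteq T$ extends to a map $\tau_n\to T$. By naturality of $j$, the vector $v$ lies in the image of $j_T$. ∎

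Together with Proposition 2.5, this proves Theorem 2.4.

## 4. Wall-crossing

### 4.1. The projection functors

Fix a block $b$ of $G$. Let $\mathcal D$ be the full subcategory of the bounded derived category of smooth representations whose objects have cohomology of finite length in $b$. Let $\mathcal D_\theta\subseteq\mathcal D$ consist of the complexes with $\theta$-tempered cohomology.

By Theorem 2.4(3), $\mathcal D_\theta$ is equivalent to the bounded derived category of $\theta$-tempered representations of finite length in $b$. (Yoneda groups between objects of finite length do not change on passing to locally finite objects.)

By Proposition 2.2, $\mathcal D$ is generated by $\mathcal D_\theta$ and by the modules $\Delta_\mu\sigma$ in $b$ with $M_\mu\ne G$. By (2.1), these modules are left orthogonal to $\mathcal D_\theta$. So the inclusion of $\mathcal D_\theta$ has a left adjoint
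$$\mathrm{pr}_\theta:\mathcal D\to\mathcal D_\theta.$$

Let $P=MN$ be a maximal proper parabolic subgroup of $G$, and let $\sigma$ be an irreducible representation of $M$. Define a linear form on slopes by
$$h_{P,\sigma}(\theta)=\langle\theta(\sigma),\varpi_P\rangle.$$
The two adjunctions give, for $X\in\mathcal D_\theta$ and all $n$,

$$
\begin{aligned}
h_{P,\sigma}(\theta)>0&\ \Longrightarrow\ \mathrm{Hom}(X,i_P\sigma[n])=0,\\
h_{P,\sigma}(\theta)<0&\ \Longrightarrow\ \mathrm{Hom}(i_P\sigma,X[n])=0.
\end{aligned} \tag{4.1}
$$

The second line uses $h_{\bar P,\sigma}=-h_{P,\sigma}$. In that case $\mathrm{pr}_\theta$ kills the component of $i_P\sigma$ in $b$.

Fix a finite-dimensional space $\Theta$ of slopes. Let $\Sigma$ be the finite set of pairs $(P,\sigma)$ such that $\sigma$ is a constituent of $r_P\pi$ for some $\pi\in b$. The *walls* are the kernels of those forms $h_{P,\sigma}$, with $(P,\sigma)\in\Sigma$, which are non-zero on $\Theta$. The category $\mathcal D_\theta$ is constant on each chamber $A$. We denote it by $\mathcal D_A$, and its projection functor by $\mathrm{pr}_A$.

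### 4.2. Crossing one wall

Let $A_+$ and $A_-$ be adjacent chambers. Choose $\theta_0$ on their common facet and on no other wall. Choose $\theta_\pm\in A_\pm$ with midpoint $\theta_0$.

Consider the finitely many numbers $\langle\theta_0(\tau),v\rangle$, where $\tau$ is a constituent of a Jacquet module of a member of $b$, and $v$ is a simple root or a vector $\varpi_Q$. We take $\theta_\pm$ so close to $\theta_0$ that those which are non-zero keep their sign when $\theta_0$ is replaced by $\theta_\pm$.

Write $\mathcal D_0$, $\mathcal D_+$ and $\mathcal D_-$ for the three tempered categories. Then $\mathcal D_\pm\subseteq\mathcal D_0$. Let $\mathcal S\subseteq\mathcal D_0$ be the triangulated subcategory generated by those $i_P\sigma$ which lie in $\mathcal D_0$ and satisfy
$$h_{P,\sigma}(\theta_0)=0<h_{P,\sigma}(\theta_+).$$
For these generators $h_{P,\sigma}(\theta_-)<0$. By (4.1),

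$$
\mathrm{Hom}(\mathcal D_+,\mathcal S)=0,\qquad\mathrm{Hom}(\mathcal S,\mathcal D_-)=0. \tag{4.2}
$$

**Proposition 4.1.** *The functor $\mathrm{pr}_{A_-}:\mathcal D_+\to\mathcal D_-$ is an equivalence. For $X\in\mathcal D_+$, the cone of $X\to\mathrm{pr}_{A_-}X$ lies in $\mathcal S$.*

*Proof.* Let $\pi\in b$ be tempered for $\theta_0$ but not for $\theta_+$. Write $\pi=L(\mu,\tau)$ with respect to $\theta_+$, so that $I=I_\mu\neq S$. By the choice of $\theta_+$, the vector $z=\theta_0(\tau)$ is dominant and $\tau$ is $\theta_0$-tempered.

On the other hand, $z$ is a $\theta_0$-exponent of $\pi$ along $P_I$. Pairing (1.2) with $z$ gives $|z-z_G|^2\le0$, so $z\in\mathfrak a_G$. By Lemma 2.1(1) for $\theta_0$, both $i_{P_I}\tau$ and $i_{\bar P_I}\tau$ are $\theta_0$-tempered. They lie in $b$, because they are indecomposable and have $\pi$ as a constituent.

Choose $\alpha\in S\smallsetminus I$ and put $P=P_{S\smallsetminus\{\alpha\}}$. Then $\langle\mu,\varpi_P\rangle>0$, since $\langle\mu,\alpha\rangle>0$ and fundamental weights have non-negative scalar products. By induction in stages and (S2), $i_{P_I}\tau$ has a filtration by generators $i_P\sigma$ of $\mathcal S$. Its constituents other than $\pi$ have $\theta_+$-parameters of smaller norm. By induction on this norm, $\mathcal D_+$ and $\mathcal S$ generate $\mathcal D_0$.

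Now repeat the argument with $\theta_-$, using $i_{\bar P_I}\tau$. This module has a filtration by modules $i_{\bar P}\sigma$ with $h_{\bar P,\sigma}(\theta_0)=0$ and $h_{\bar P,\sigma}(\theta_-)<0$. These are again generators of $\mathcal S$. So $\mathcal D_-$ and $\mathcal S$ also generate $\mathcal D_0$.

With (4.2), we obtain two semiorthogonal decompositions of $\mathcal D_0$. Both $\mathcal D_+$ and $\mathcal D_-$ therefore map by equivalences to $\mathcal D_0/\mathcal S$. Each $X\in\mathcal D_0$ fits into a triangle $Y\to X\to X_-$ with $Y\in\mathcal S$ and $X_-\in\mathcal D_-$, and $X_-=\mathrm{pr}_{A_-}X$ by (4.2). Thus $\mathrm{pr}_{A_-}$ restricts to the composite $\mathcal D_+\simeq\mathcal D_0/\mathcal S\simeq\mathcal D_-$. ∎

### 4.3. The general case

A *gallery* is a sequence of successively adjacent chambers. It is *minimal* if it crosses no wall twice. Any two chambers are joined by a minimal gallery.

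**Theorem 4.2.** *For any two chambers $A$ and $A'$, the functor $\mathrm{pr}_{A'}:\mathcal D_A\to\mathcal D_{A'}$ is an equivalence. For every minimal gallery $A=A_0,\dots,A_n=A'$, it is isomorphic to $\mathrm{pr}_{A_n}\circ\dots\circ\mathrm{pr}_{A_1}$.*

*Proof.* Apply Proposition 4.1 with $A_+=A_0$ and $A_-=A_1$. Let $i_P\sigma$ be a generator of $\mathcal S$. It has an irreducible subrepresentation in $b$, so $(P,\sigma)\in\Sigma$ by adjunction. The kernel of $h_{P,\sigma}$ is thus a wall through $\theta_0$, namely the wall between $A_0$ and $A_1$.

The form $h_{P,\sigma}$ is negative on $A_1$, and the gallery does not cross this wall again. So it is negative on $A_n$. By (4.1), $\mathrm{pr}_{A_n}$ kills $\mathcal S$. Hence $\mathrm{pr}_{A_n}\simeq\mathrm{pr}_{A_n}\circ\mathrm{pr}_{A_1}$ on $\mathcal D_{A_0}$. We conclude by induction on $n$. ∎

By Salvetti's theorem [Sa], the fundamental groupoid of the complement of the complexified walls, based at the chambers, is generated by the crossings between adjacent chambers. Its relations identify minimal galleries with the same ends. This proves Theorem 2.

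**Corollary 4.3.** *The number of $\theta$-tempered members of $b$ is the same for all $\theta\in\Theta$ outside the walls.*

*Proof.* It is the rank of the Grothendieck group of $\mathcal D_\theta$. ∎

### 4.4. The Aubert involution

On the Grothendieck group, put
$$\mathsf D=\sum_{I\subseteq S}(-1)^{|I|}\,i_{P_I}r_{P_I},$$
and define $\mathsf D$ in the same way on Levi subgroups. By (S2) and Lemma 1.4, it preserves slopes. We use the identity $r_P\circ\mathsf D=\mathsf D\circ r_{\bar P}$ of [Au, Théorème 1.7(2)]. Its proof rests only on the geometric lemma, so it is valid over $R$.

Let $w_0$ be the longest element of $W$, and put $\mu'=-w_0\mu$ for $\mu\in C$. Since $w_0$ conjugates $P_\mu$ to $\bar P_{\mu'}$, the identity gives

$$
r^{\mu'}_{-\theta}\,\mathsf D(x)=\mathsf D\bigl(w_0\cdot r^\mu_\theta\,x\bigr). \tag{4.3}
$$

The subscripts indicate which slope is used.

**Theorem 4.4.** *Let $\pi=L_\theta(\mu,\sigma)$, and write $\mathsf D(w_0\cdot\sigma)=\sum m_\rho\,\rho$ with $m_\rho\ne0$.*

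1. *Each $\rho$ is tempered for $-\theta$, and*
$$\mathsf D(\pi)-\sum m_\rho\,L_{-\theta}(\mu',\rho)$$
*is a combination of irreducible representations whose $(-\theta)$-parameters have norm $<|\mu|$.*
2. *If $G$ is an inner form of $\mathrm{GL}_n$, then $\pi^\star=L_{-\theta}(\mu',w_0\cdot\sigma^\star)$.*
3. *Suppose that no form $h_{P,\sigma'}$ with $(P,\sigma')\in\Sigma$ vanishes at $\theta$. On Grothendieck groups, the inverse of $\mathrm{pr}_\theta:\mathcal D_{-\theta}\to\mathcal D_\theta$ is the component in $b$ of $(-1)^{|S|}\mathsf D$.*

*Proof.* By (4.3) and Lemma 2.1, $r^u_{-\theta}\mathsf D(\pi)$ vanishes when $|u|\ge|\mu|$ and $u\ne\mu'$. For $u=\mu'$, it equals $\mathsf D(w_0\cdot\sigma)$. Corollary 2.3(2) gives (1).

In the situation of (2), $\pi^\star$ is the unique term of $\mathsf D(\pi)$ with the cuspidal support of $\pi$ [MS4]. By (1), the representation $L_{-\theta}(\mu',w_0\cdot\sigma^\star)$ is a term of $\mathsf D(\pi)$. Its cuspidal support is that of $\sigma^\star$, hence that of $\sigma$, hence that of $\pi$. This proves (2).

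For (3), let $\pi\in b$ be $\theta$-tempered. By (1), the terms of $\mathsf D(\pi)$ are $(-\theta)$-tempered. By hypothesis, the inequalities of Definition 1.5 are strict for $\pi$. So for $I\ne S$, the representation $i_{P_I}r_{P_I}\pi$ has a filtration by modules $i_P\sigma'$ with $h_{P,\sigma'}(\theta)<0$. Their components in $b$ are killed by $\mathrm{pr}_\theta$, by (4.1). Only the term $I=S$ remains, and it is $(-1)^{|S|}\pi$. ∎

### 4.5. Complement: inner forms of $\mathrm{GL}_n$

We return to Example 1.4(c). A supercuspidal support made of the $\rho\nu_\rho^i$ is a vector $d\in\mathbf N^{\mathbf Z/e}$. For $d\neq0$, put
$$s(d)=\frac{\sum_id_it_i}{\sum_id_i}.$$
Let $\delta=(1,\dots,1)$. By [MS1, Théorème 9.36], the irreducible representations with supercuspidal support $d$ are in bijection with the multisegments of support $d$.

**Proposition 4.5.** *The number of tempered irreducible representations with supercuspidal support $d$ is the number of multisegments of support $d$ all of whose segments have slope $s(d)$. If the $t_i$ are linearly independent over $\mathbf Q$, this number is:*

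- *one, if $d$ is a multiple of the support of a segment whose length is not divisible by $e$;*
- *the number of $e$-multipartitions of $w$, if $d=w\delta$;*
- *zero otherwise.*

*Proof.* By Proposition 2.2, the irreducible representations with support $d$ correspond to the sequences of tempered irreducible representations whose supports $d^1,\dots,d^r$ have sum $d$ and satisfy $s(d^1)>\dots>s(d^r)$. Grouping the segments of a multisegment by slope gives the same description of the multisegments of support $d$. The first assertion follows by induction on $\sum d_i$.

If the $t_i$ are linearly independent, two supports have the same slope exactly when they are proportional. The support of a segment whose length is not divisible by $e$ takes two consecutive values. It is therefore primitive, is not proportional to $\delta$, and determines the segment. There are $e$ segments of each length divisible by $e$, and their supports are multiples of $\delta$. The second assertion follows. ∎

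**Example 4.6.** Let $G=\mathrm{GL}_2(F)$, with $\ell$ odd and dividing $q+1$. Put $\chi_0=|\cdot|^{-1/2}$ and $\chi_1=|\cdot|^{1/2}$. The representation $\chi_0\times\chi_1$ is uniserial, with socle $1$, a cuspidal middle term $\mathrm{st}$, and head $\nu=|\det|$.

For $t_0<t_1$, the tempered members of this block are $1$ and $\mathrm{st}$. For $t_0>t_1$, they are $\nu$ and $\mathrm{st}$. The equivalence from the second chamber to the first fixes $\mathrm{st}$. It sends $\nu$ to $X[1]$, where $X$ is the subrepresentation of length two of $\chi_0\times\chi_1$.

### 4.6. Complement: decomposition numbers

Let $\theta$ be a slope over $\overline{\mathbf F}_\ell$ and $\tilde\theta$ a slope over $\overline{\mathbf Q}_\ell$. We call them *compatible* if, for every integral irreducible representation $\tilde\sigma$ of a Levi subgroup, all the terms of its reduction $\mathbf r_\ell(\tilde\sigma)$ have slope $\tilde\theta(\tilde\sigma)$.

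Every slope $\theta$ of Example 1.4(b) has a compatible $\tilde\theta$. If the excursion operators act on $\tilde\sigma$ by integral scalars, reduce its parameter modulo $\ell$ and apply the recipe defining $\theta$. Otherwise put $\tilde\theta(\tilde\sigma)=0$. Condition (S2) holds because this integrality is unchanged by parabolic induction, by the finiteness result [DHKM, Corollary 1.8].

**Proposition 4.7.** *Let $\theta$ and $\tilde\theta$ be compatible, and let $\tilde\pi=L_{\tilde\theta}(\mu,\tilde\sigma)$ be integral. Then $\tilde\sigma$ is integral, the terms of $\mathbf r_\ell(\tilde\sigma)$ are tempered, and*
$$[\mathbf r_\ell(\tilde\pi):L_\theta(\mu,\sigma)]=[\mathbf r_\ell(\tilde\sigma):\sigma]$$
*for every irreducible $\sigma\in\mathcal T_\mu$. All other terms of $\mathbf r_\ell(\tilde\pi)$ have parameters of norm $<|\mu|$.*

*Proof.* Jacquet functors are exact and preserve admissible lattices, by Theorem 1.1(3). So $\tilde\sigma=r^\mu\tilde\pi$ is integral, and Jacquet functors commute with $\mathbf r_\ell$. By compatibility, $r^u\mathbf r_\ell(\tilde\pi)=\mathbf r_\ell(r^u\tilde\pi)$ for every $u\in C$. This vanishes if $|u|\ge|\mu|$ and $u\neq\mu$, and equals $\mathbf r_\ell(\tilde\sigma)$ if $u=\mu$. We conclude by Corollary 2.3(2). ∎
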